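\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathcal X}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Bd}{\mathcal B}
\newcommand{\jx}{\langle x\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Generic infinite time bubbling]{Generic infinite time bubbling for the $SU(2)$ Yang-Mills heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that infinite time blow-up can be the typical behaviour of the four-dimensional Yang-Mills heat flow, with no symmetry assumption and no restriction on the energy. On $\R^4$, in each topological class of charge $\pm1$, $\pm2$ or $\pm3$, the smooth finite energy data that blow up form a dense $G_\delta$ set. In every charge, a generic solution either blows up or relaxes to the minimal energy. On $\mathbb{CP}^2$, on $S^2\times S^2$ and on flat tori, the curvature of a generic solution with $c_2=1$ tends to infinity. The proof on $\R^4$ combines a weighted {\L}ojasiewicz inequality with a way of shrinking the limiting instanton by perturbations of the initial datum near spatial infinity.
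\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gradient flow is expected to carry a typical initial state to a critical point. For a conformally invariant energy this can fail through concentration, and one would like to know whether the failure is confined to special data. We show that for the Yang-Mills heat flow in dimension four it is not.

Let $E\to M$ be an $SU(2)$-bundle over an oriented Riemannian four-manifold. Let $F_A=F_A^++F_A^-$ be the curvature of a connection $A$, split into its self-dual and anti-self-dual parts. The energy and the charge of $A$ are
$$
YM(A)=\frac12\int_M|F_A|^2,\qquad \kappa=\frac1{8\pi^2}\int_M\left(|F_A^-|^2-|F_A^+|^2\right).
$$
The norm is chosen so that $\kappa=c_2(E)$ when $M$ is closed. Thus
\begin{equation}\label{bog}
YM(A)=4\pi^2\kappa+\|F_A^+\|_{L^2}^2 .
\end{equation}
One has $YM(A)\ge4\pi^2|\kappa|$, and the connections that attain this bound are the \emph{instantons}. The Yang-Mills heat flow is
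\begin{equation}\label{flow}
\frac{\partial A}{\partial t}=-D_A^*F_A,\qquad A(0)=A_0 .
\end{equation}

\medskip
{\bf Earlier work on the long time behaviour.}
The flow converges in dimensions two and three \cite{Rade}, and it can blow up in finite time in dimensions five and higher \cite{Naito}. The theory in dimension four was founded by Struwe \cite{Struwe} and Schlatter \cite{Schlatter}. Waldron \cite{W2} proved that there are no finite time singularities, as conjectured in \cite{SST}. What remains is the behaviour as $t\to\infty$.

Convergence is known below explicit energy thresholds, by work of Waldron \cite{W1}, Oh and Tataru \cite{OT}, and Dayaprema and Waldron \cite{DW1,DW2}. In the other direction, Sire, Wei and Zheng \cite{SWZ} used parabolic gluing to construct solutions on $\R^4$ that bubble at infinite time. They concluded that convergence should not be expected in general. With Zhou \cite{SWZZ} they later found $SO(4)$-equivariant solutions near the basic instanton whose scale shrinks, grows or oscillates, according to a slowly decaying tail of the datum. That mechanism was discovered by Gustafson, Nakanishi and Tsai \cite{GNT} for the $2$-equivariant harmonic map flow.

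All these results concern data that are specially prepared or have restricted energy. Here we treat \emph{generic} data of \emph{arbitrary} energy.

\medskip
{\bf Generic bubbling on $\R^4$.}
Fix the bundle with $c_2=\kappa$ over $S^4=\R^4\cup\{\infty\}$ and trivialize it outside the unit ball of $\R^4$. Fix a smooth connection $A_*$, with covariant derivative $\nabla$, which is the product connection outside that ball. Using the Euclidean metric, set
\begin{align*}
\X_\kappa&=\{A_*+a:\ a\in L^4(\R^4),\ \nabla^ja\in L^2(\R^4)\text{ for all }j\ge1\},\\
\Sch_\kappa&=\{A_*+a:\ a\text{ is of Schwartz class}\}.
\end{align*}
Both are affine Fr\'echet spaces, and $\Sch_\kappa$ embeds continuously and densely in $\X_\kappa$. The space $\X_\kappa$ is the smooth version of the energy space: it requires of $a$ only the decay of a form in $\dot H^1$. The flow \eqref{flow} is globally defined on $\X_\kappa$. We say that a solution \emph{blows up} if
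$$
\limsup_{t\to\infty}\|F_{A(t)}\|_{L^\infty}=\infty .
$$

\begin{theorem}\label{t1}
Let $1\le|\kappa|\le3$. The data whose solution blows up form a dense $G_\delta$ subset of $\X_\kappa$. For each such solution there are $t_n\to\infty$, $\lambda_n\to0$ and $x_n\in\R^4$ such that $\lambda_nA(x_n+\lambda_nx,t_n)$ converges in $C^\infty_{loc}$, modulo gauge, to a non-flat Yang-Mills connection of finite energy.
\end{theorem}

In particular, in the class of the BPST instanton, the data whose flow converges smoothly form a meagre set. The conclusion is false in $\X_0$, where small data decay \cite{OT}. It is also false in $\Sch_\kappa$, where data with $\|F^+\|_{L^2}^2<8\pi^2$ converge \cite{DW2}. In all classes we have the following alternative.

\begin{theorem}\label{t2}
Let $\kappa\in\mathbb Z$.

(1) For a residual set of data in $\X_\kappa$, either the solution blows up or $YM(A(t))\to4\pi^2|\kappa|$.

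(2) For a residual set of data in $\Sch_\kappa$, either the solution blows up or it converges smoothly to an instanton.
\end{theorem}

Thus the non-minimal Yang-Mills connections of \cite{SSU,SS} are not smooth limits of generic solutions.

\medskip
{\bf Generic bubbling on closed manifolds.}
On a closed manifold there is no spatial infinity to exploit, but bubbling can still be generic. Recall that a Yang-Mills connection is \emph{weakly stable} if the second variation of $YM$ at it is nonnegative.

\begin{theorem}\label{t3}
Let $M$ be closed. For a residual set of smooth connections on $E$, either the solution converges smoothly to a weakly stable Yang-Mills connection, or
\begin{equation}\label{full}
\lim_{t\to\infty}\|F_{A(t)}\|_{L^\infty}=\infty .
\end{equation}
Suppose that $c_2(E)=1$ and that $M$ is conformal to a flat torus, to a product of two round $2$-spheres, or to the Fubini-Study $\mathbb{CP}^2$ with its complex orientation. Then \eqref{full} holds for a residual set of data.
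\end{theorem}

These results have limits. We do not prove Theorem \ref{t1} for $|\kappa|\ge4$. The restriction on the charge enters only through Lemma \ref{ladhm}. We obtain neither the rate of the generic blow-up nor the type of the bubble. We also do not decide whether generic solutions on the round $S^4$ converge.

\medskip
{\bf The main difficulties and the method.}
We suppose that the curvature is bounded by one constant for all solutions starting in some open set, and we derive a contradiction. Baire arguments of this form have been used to find unbounded orbits of Hamiltonian equations \cite{Hani,GG}. There are two steps.

The first step finds a solution in the open set whose energy tends to the minimum. Non-minimal Yang-Mills connections are unstable, by a theorem of Bourguignon and Lawson \cite{BL}. But the linearized operator on $\R^4$ is not Fredholm on $L^2$, and we do not know that the solution converges. It could drift along a family of critical points whose unstable directions keep changing. We combine Waldron's weighted energy identity \cite{W2} with a weighted form of the {\L}ojasiewicz-Simon inequality \cite{Simon}, and obtain
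$$
\int_0^\infty t\,\|\partial_tA\|_{L^2}^2\,dt<\infty .
$$
This falls just short of finite length. It does suffice to carry an unstable direction back to $t=0$ by the logarithmic convexity method of Agmon and Nirenberg \cite{AN}.

The second step shrinks the limiting instanton. We add to the datum a term of $\dot H^1$ size $\varepsilon$, supported in a very distant annulus. This lowers the second moment of the limiting energy density by an amount of order $\varepsilon$. It is the effect found in \cite{GNT,SWZZ}. Here we capture it by an almost conserved pairing, which requires no symmetry and no modulation analysis. We then use about $1/\varepsilon$ disjoint annuli. The total perturbation has size $O(\sqrt\varepsilon)$, yet it would make the second moment negative.

\section{Preliminaries}

We work on $\R^4$ until Section \ref{sclosed}. After reversing the orientation if necessary, we assume $\kappa\ge0$. We write $\dot A=\partial_tA$, $\jx=(1+|x|^2)^{1/2}$ and $\|\cdot\|=\|\cdot\|_{L^2}$. Contraction with the radial vector field is denoted by $\iota_x$, and $\#$ denotes a universal bilinear product.

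\subsection{Basic estimates for the flow.}
If $A_0\in\X_\kappa$, then $D_{A_0}^*F_{A_0}\in H^\infty=\bigcap_mH^m$. The Donaldson-De Turck trick (\cite[\S6.3]{DK}, \cite{Struwe}) turns \eqref{flow} into a semilinear heat equation for $A-A_0$ in $H^m$. The usual theory gives a solution for which $A-A_0$ is smooth in time with values in $H^\infty$. It is unique in this class, depends continuously on $A_0$, and exists as long as the curvature is bounded. The same argument with polynomial weights shows that $\Sch_\kappa$ is preserved.

By \cite[Theorem 1.1]{W2}, a finite energy solution does not become singular at any point in finite time. The local energy inequality and $\epsilon$-regularity bound the curvature near spatial infinity on finite time intervals. Hence all these solutions are global.

We have $\frac d{dt}YM(A)=-\|\dot A\|^2$. Define
$$
e(A_0)=\lim_{t\to\infty}YM(A(t)),\qquad \Bd_K=\Big\{A_0\in\X_\kappa:\ \sup_{t\ge0}\|F_{A(t)}\|_{L^\infty}\le K\Big\}.
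$$
By continuous dependence, $\Bd_K$ is closed and $e$ is upper semicontinuous. We say that $A_0$ \emph{relaxes} if $e(A_0)=4\pi^2\kappa$. By \eqref{bog}, this means that $\|F^+(t)\|$ decreases to $0$.

The Bianchi identity gives $\dot A=-2D_A^*F^+$. The Weitzenb\"ock formulas give
$$
(\partial_t+\nabla_A^*\nabla_A)F^\pm=F^\pm\#F^\pm,\qquad(\partial_t+\nabla_A^*\nabla_A)\dot A=F\#\dot A;
$$
see \cite{W1,W2}. By Kato's inequality, there is a universal $C_*$ such that
\begin{equation}\label{kato}
\begin{gathered}
(\partial_t-\Delta)|F|\le C_*|F|^2,\qquad(\partial_t-\Delta)|F^+|\le C_*|F^+|^2,\\
(\partial_t-\Delta)|\dot A|\le C_*|F||\dot A| .
\end{gathered}
\end{equation}
In particular, for $t\ge T$,
\begin{equation}\label{dom}
|F^+(t)|\le\exp\Big(C_*\int_T^t\|F^+\|_{L^\infty}ds\Big)\,e^{(t-T)\Delta}|F^+(T)| .
\end{equation}
Suppose that $r^2|F|\le K$ on $Q=B_r(x)\times[t-r^2,t]$. Interior estimates for the above equations give, at $(x,t)$,
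\begin{equation}\label{int}
\begin{gathered}
r^{j+2}|\nabla_A^jF|\le C,\qquad r^j|\nabla_A^jF^+|\le C\sup_Q|F^+|,\\
r^{j+3}|\nabla_A^j\dot A|\le C\|\dot A\|_{L^2(Q)},
\end{gathered}
\end{equation}
with $C=C(j,K)$. We use $\epsilon$-regularity in the following form. Its standard proof is recalled in the Appendix.

\begin{lemma}\label{leps}
There are universal constants $\eta_0,C>0$ with the following property. Let $u\ge0$ satisfy $(\partial_t-\Delta)u\le C_*u^2$ on $B_r(x)\times[T,t]$, and let $\|u(s)\|_{L^2(B_r(x))}\le\eta\le\eta_0$ for all $s$. If $t-T\ge r^2$, or if $u(\cdot,T)\le\eta r^{-2}$, then $u(x,t)\le C\eta r^{-2}$.
\end{lemma}

Take $u=|F|$ and $r=|x|/2$. Suppose that $\|F(t)\|_{L^2(|x|\ge\rho)}\le\eta\le\eta_0$ for all $t\ge T$, and that $|x|^2|F(x,T)|\le\eta$ for $|x|\ge\rho$. Then, with a universal constant $C_\sharp$,
\begin{equation}\label{ext}
|x|^2|F(x,t)|\le C_\sharp\eta\qquad\text{for }|x|\ge2\rho,\ t\ge T .
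\end{equation}

Finally, define the second moment
$$
I(A)=\int_{\R^4}|x|^2|F_A|^2dx .
$$
Waldron \cite[\S2]{W2} showed that $\frac12\partial_t|F|^2+|\dot A|^2=\partial_i\partial_jS_{ij}$, where the stress-energy tensor $S$ is traceless. For solutions in $\Sch_\kappa$, it follows that
\begin{equation}\label{moment}
I(A(t))+2\int_0^t\big\||x|\dot A\big\|^2ds=I(A_0).
\end{equation}

\subsection{The linearized operator.}
Let $\mathcal H_A(a)=\|D_Aa\|^2+2\langle F_A,a\wedge a\rangle$ be the second variation of $YM$. Define the self-adjoint operator $L_A=\nabla_A^*\nabla_A+F_A\#$ by
$$
\langle L_Aa,a\rangle=\mathcal H_A(a)+\|D_A^*a\|^2 .
$$
Let $A(t)$ solve \eqref{flow}. The De Turck equation
$$\partial_t(A+a)=-D_{A+a}^*F_{A+a}-D_{A+a}D_A^*a$$
takes the form
\begin{equation}\label{dt}
\partial_ta+L_{A(t)}a=N(a),\qquad N(a)=a\#\nabla_Aa+a\#a\#a .
\end{equation}
If $a$ solves \eqref{dt}, then $A(t)+a(t)$ is gauge equivalent to the solution of \eqref{flow} with datum $A_0+a(0)$.

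\begin{lemma}\label{lneg}
Let $A_\infty$ be a finite energy Yang-Mills connection on $\R^4$ that is not an instanton. Then $\langle L_{A_\infty}\psi,\psi\rangle<0$ for some $\psi\in C_c^\infty$.
\end{lemma}

\begin{proof}
The connection extends to $S^4$ by \cite{Uh1}. Every weakly stable $SU(2)$ Yang-Mills connection on $S^4$ is an instanton \cite{BL}. The form $\mathcal H$ is conformally invariant, and a point has zero $W^{1,2}$ capacity. So $\mathcal H_{A_\infty}(b)<0$ for some $b\in C_c^\infty(\R^4)$.

Write $D=D_{A_\infty}$. On sections of the adjoint bundle, $D^*D$ is essentially self-adjoint and has trivial $L^2$ kernel. Hence there are $\phi\in C_c^\infty$ for which $\|D^*(b-D\phi)\|$ is arbitrarily small. By gauge invariance, $\mathcal H_{A_\infty}(b-D\phi)=\mathcal H_{A_\infty}(b)$. Take $\psi=b-D\phi$.
\end{proof}

\subsection{ADHM instantons and their tails.}\label{sinst}
Let $B$ be an instanton of charge $\kappa\ge1$, so that $F_B^+=0$. Its dilation mode is $Z_B=\iota_xF_B$. The form $D_BZ_B=(x\cdot\nabla_B+2)F_B$ is anti-self-dual, and $D_B^*F_B=0$. Therefore
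\begin{equation}\label{Z}
(D_BZ_B)^+=0,\qquad D_B^*(|x|^2F_B)=-2Z_B .
\end{equation}

Apply the inversion $x\mapsto x/|x|^2$, the removal of singularities and elliptic $\epsilon$-regularity \cite{Uh1}. After decreasing $\eta_0$, we get
\begin{equation}\label{decay}
\|F_B\|_{L^2(|x|\ge\rho)}\le\eta_0\quad\Longrightarrow\quad|F_B|\le C\rho^2|x|^{-4}\ \text{ for }|x|\ge2\rho .
\end{equation}
Moreover, in the radial gauge centred at $\infty$,
\begin{equation}\label{tail}
B=O(|x|^{-3}),\qquad Z_B=|x|^{-4}\iota_x\mu+O(|x|^{-4}).
\end{equation}
Here $\mu$ is a constant $su(2)$-valued $2$-form, and $-\mu$ is the curvature of the inverted connection at the origin. Put
$$
m(B)=|\mu|=\lim_{|x|\to\infty}|x|^4|F_B(x)| .
$$

\begin{lemma}\label{ladhm}
If $1\le\kappa\le3$, then $m(B)>0$.
\end{lemma}

This is a short computation with the ADHM construction, given in the Appendix.

Let $\mathcal K(K,I_0)$ be the set of instantons of charge $\kappa$ with $|F_B|\le K$ and $I(B)\le I_0$. These instantons have uniformly small energy near $\infty$. So $\mathcal K(K,I_0)$ is compact modulo gauge in $C^\infty(S^4)$. On this set,
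\begin{equation}\label{unif}
|F_B|\le C\jx^{-4},\qquad\text{and}\qquad m(B)\ge m_0>0\ \text{ if }\kappa\le3,
\end{equation}
where $C$ and $m_0$ depend only on $\kappa$, $K$ and $I_0$.

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\subsection{Solutions that do not relax.}
The first step shows that such solutions are unstable when their curvature is bounded.

\begin{prop}\label{p1}
Let $A_0\in\Sch_\kappa\cap\Bd_K$, and suppose that $A_0$ does not relax. Then there are a Schwartz form $b$, a sequence $\varepsilon_n\to0$ and a constant $c_0>0$ such that
$$
e(A_0+\varepsilon_nb)\le e(A_0)-c_0 .
$$
\end{prop}

The proof is in Section \ref{s4}.

\subsection{Solutions that relax.}
If $A_0\in\Sch_\kappa\cap\Bd_K$ relaxes, then its solution converges smoothly to an instanton of charge $\kappa$ (Lemma \ref{lconv}). We call this instanton the \emph{limit} of $A_0$.

Fix $0\le\chi\in C_c^\infty((1,2))$, normalized so that $\int_{\R^4}\chi(|x|)|x|^{-4}|\iota_x\mu|^2dx=|\mu|^2$ for all constant $2$-forms $\mu$. For $R\ge1$ set
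$$
b_{\mu,R}=R^{-2}\chi(|x|/R)\,\iota_x\mu .
$$
By scaling,
\begin{equation}\label{bnorm}
\|b_{\mu,R}\|_{L^4}\le C|\mu|,\qquad\|\nabla^jb_{\mu,R}\|\le C_j|\mu|R^{1-j}\quad(j\ge1).
\end{equation}

\begin{prop}\label{p2}
Let $\kappa\ge1$ and $K,I_0>0$. There are $\varepsilon_0,C>0$, depending only on $\kappa,K,I_0$, with the following property.

Suppose that $A_0\in\Sch_\kappa\cap\Bd_K$ relaxes and that its limit $B$ satisfies $I(B)\le I_0$. Then there is a constant form $\mu$ with $|\mu|=m(B)$ for which the following holds. Let $0<\varepsilon\le\varepsilon_0$, and assume that $A_0+\varepsilon b_{\mu,R}\in\Bd_K$ for all large $R$. Then, for all large $R$, this datum relaxes and its limit $B'$ satisfies
$$
I(B')\le I(B)-4\varepsilon\,m(B)^2+C\varepsilon^{3/2}.
$$
\end{prop}

How large $R$ must be depends on $A_0$ and $\varepsilon$. It is essential that $\varepsilon_0$ and $C$ do not. The proof is in Section \ref{s5}.

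\subsection{Proof of Theorem \ref{t2}.}
The function $e$ is upper semicontinuous on the Baire space $\Sch_\kappa$. So the set $\mathcal C$ of continuity points of $e|_{\Sch_\kappa}$ is residual in $\Sch_\kappa$. By Proposition \ref{p1},
\begin{equation}\label{cont}
\text{every }A_0\in\mathcal C\cap\Bd_K\text{ relaxes.}
\end{equation}
Together with Lemma \ref{lconv}, this proves (2).

By \cite[Theorem 1.1(a)]{DW2}, a finite energy solution with $\|F^+\|^2<8\pi^2$ at one time has $\|F^+(t)\|\to0$. So the set $\mathcal R$ of relaxing data is open in $\X_\kappa$, and $\Bd_K\setminus\mathcal R$ is closed. By \eqref{cont}, this closed set is disjoint from $\mathcal C$, which is dense in $\X_\kappa$. Hence $\bigcup_{K\in\mathbb N}(\Bd_K\setminus\mathcal R)$ is meagre, which proves (1).\qed

\subsection{Proof of Theorem \ref{t1}.}
The set of data that blow up is the complement of $\bigcup_{K\in\mathbb N}\Bd_K$. We must show that each closed set $\Bd_K$ has empty interior. Suppose not, and choose $A_0\in\mathcal C$ in the interior of $\Bd_K$. There are $J\in\mathbb N$ and $r_0>0$ such that
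\begin{equation}\label{ball}
\|a\|_{L^4}+\sum_{j=1}^J\|\nabla^ja\|<r_0\quad\Longrightarrow\quad A_0+a\in\Bd_K .
\end{equation}
By \eqref{cont}, $A_0$ relaxes. Let $B_0$ be its limit, let $I_0=I(B_0)$, and let $m_0$ be as in \eqref{unif}. Take $\varepsilon\le\varepsilon_0$ so small that $C\varepsilon^{3/2}\le3\varepsilon m_0^2$ in Proposition \ref{p2}. Let $N$ be the least integer greater than $I_0/(\varepsilon m_0^2)$.

Consider any sum
$$
a=\varepsilon\sum_{i=1}^nb_{\mu_i,R_i},\qquad n\le N,\quad R_{i+1}\ge2R_i,\quad|\mu_i|\le\sup_{\mathcal K(K,I_0)}m .
$$
Its terms have disjoint supports. By \eqref{bnorm}, the sum of norms in \eqref{ball} is at most $C\varepsilon\sqrt N\le C\sqrt\varepsilon$. We decrease $\varepsilon$ until this is less than $r_0$. Then $A_0+a\in\Bd_K$ for all such sums.

We can now apply Proposition \ref{p2} $N$ times. Suppose that $i<N$ and that $A_i=A_0+\varepsilon\sum_{l\le i}b_{\mu_l,R_l}$ relaxes, with limit $B_i\in\mathcal K(K,I_0)$. The proposition gives $\mu_{i+1}$ and $R_{i+1}\ge2R_i$ such that $A_{i+1}$ relaxes and
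$$
I(B_{i+1})\le I(B_i)-\varepsilon m_0^2 .
$$
In particular $B_{i+1}\in\mathcal K(K,I_0)$, so the same constants apply at the next step. We arrive at $I(B_N)<0$, which is impossible.

It remains to extract the bubble. If a solution blows up, choose $t_n\to\infty$ such that
$$\lambda_n^{-2}:=\|F(t_n)\|_{L^\infty}=\max_{t\le t_n}\|F(t)\|_{L^\infty}\to\infty,$$
and choose $x_n$ with $|F(x_n,t_n)|\ge\lambda_n^{-2}/2$. The parabolically rescaled solutions have $|F|\le1$ on $\R^4\times[-1,0]$, and the energy that they dissipate there tends to $0$. By \eqref{int}, a subsequence converges modulo gauge to a non-flat Yang-Mills connection of finite energy.\qed

\section{Proof of Proposition \ref{p1}}\label{s4}

Throughout this section, $A(t)$ is the solution with datum $A_0\in\Sch_\kappa\cap\Bd_K$. Constants may depend on this solution. We put
$$
\delta(t)=YM(A(t))-e(A_0),\qquad w(t)=\|\jx\dot A(t)\| .
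$$
By the energy identity and \eqref{moment}, $w\in L^2(0,\infty)$. Also $\frac d{dt}\|\dot A\|^2\le C\|\dot A\|^2$, so $\|\dot A(t)\|\to0$.

\subsection{Compactness.}\label{scomp}
Let $t_n\to\infty$. By \eqref{int}, a subsequence of $A(t_n)$ converges modulo gauge in $C^\infty_{loc}(\R^4)$ to a Yang-Mills connection $A_\infty$. By \eqref{moment}, no energy escapes to infinity. So $A_\infty$ has energy $e(A_0)$ and charge $\kappa$. It extends smoothly to $S^4$.

Each $A(t_n)$ is smooth on $S^4$, and the convergence holds modulo gauge in $W^{1,2}(S^4)$. To see this, fix a ball about $\infty$ on which all the $A(t_n)$ have small energy, and use the Coulomb gauges $a_n$ of \cite{Uh2} there. A subsequence converges to some $a_\infty$, weakly in $W^{1,2}$ and smoothly away from $\infty$. The curvatures converge in $L^2$ near $\infty$, by \eqref{moment}. Apply the elliptic estimate for $d\oplus d^*$ to a cut-off of $a_n-a_\infty$. The quadratic terms can be absorbed, because the $L^4$ norms are small. This gives strong convergence near $\infty$. The two gauges are then glued along an annulus on which both converge smoothly, as in \cite[\S4.4]{DK}.

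\subsection{A weighted {\L}ojasiewicz inequality.}

\begin{lemma}\label{lloj}
There are $q\in(1,2]$ and $C$ such that $\delta\le C(\|\dot A\|^q+w^2)$ for all large $t$. Consequently
\begin{equation}\label{tint}
\int_0^\infty t\,\|\dot A\|^2dt<\infty .
\end{equation}
\end{lemma}

\begin{proof}
If the first claim fails, there are $t_n\to\infty$ at which $\delta>n(\|\dot A\|^{1+1/n}+w^2)$. Pass to a subsequence with a limit $A_\infty$ as in \S\ref{scomp}. Since $\|\dot A(t_n)\|\le1$ for large $n$, it suffices to prove the inequality along this subsequence, with constants depending on $A_\infty$.

Let $H=\{a\in W^{1,2}(S^4):D_{A_\infty}^*a=0\}$, where the round metric is used. We need the slice theorem of Feehan and Maridakis \cite{FM} for the borderline exponent. It states that a smooth connection which is $W^{1,2}$-close to $A_\infty$ is gauge equivalent to $A_\infty+a$, where $a\in H$ and $\|a\|_{W^{1,2}}$ is at most a constant times the original distance. So we may write $A(t_n)=A_\infty+a$ with $a\in H$ small. Then $\delta=f(a)$, where
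$$
f(a)=YM(A_\infty+a)-YM(A_\infty).
$$

The function $f$ is a continuous polynomial on $H$. Its Hessian $f''(0):H\to H^*$ is Fredholm, with a kernel $V$ that consists of smooth forms. Let $V^\perp$ be the $L^2$-orthogonal complement of $V$ in $H$. The implicit function theorem gives an analytic map $\xi\mapsto\sigma(\xi)\in\xi+V^\perp$, defined near $0\in V$, such that
\begin{equation}\label{LS}
f'(\sigma(\xi))|_{V^\perp}=0 .
\end{equation}
The theorem also applies in $W^{4,2}$. Hence the forms $\psi_i=\partial\sigma/\partial\xi_i$ are uniformly bounded on $S^4$.

Put $g=f\circ\sigma$. By the {\L}ojasiewicz inequality in finite dimensions, $|g|\le C|\nabla g|^p$ near $0$, for some $p\in(1,2]$. Write $a=\sigma(\xi)+h$ with $h\in V^\perp$. By \eqref{LS},
$$
\|h\|_H\le C\|f'(a)\|_{H^*},\qquad f(a)=g(\xi)+O(\|h\|_H^2).
$$
Differentiating \eqref{LS} gives $f''(\sigma(\xi))(\psi_i,h)=0$. Therefore $\partial_ig(\xi)=f'(a)\psi_i+O(\|h\|_H^2)$, and
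\begin{equation}\label{refined}
f(a)\le C\max_i|f'(a)\psi_i|^p+C\|f'(a)\|_{H^*}^2 .
\end{equation}

By conformal invariance, $|f'(a)\psi|\le\int_{\R^4}|\dot A||\psi|\,dx$, with Euclidean norms on the right. Hardy's inequality at $\infty\in S^4$ reads $\|\jx^{-1}\psi\|\le C\|\psi\|_{W^{1,2}(S^4)}$. Hence $\|f'(a)\|_{H^*}\le Cw$. In the Euclidean norm, $|\psi_i|\le C\jx^{-2}$. So for every $\gamma\in(0,1)$,
$$
|f'(a)\psi_i|\le C_\gamma\|\jx^\gamma\dot A\|\le C_\gamma\|\dot A\|^{1-\gamma}w^\gamma .
$$
Young's inequality and \eqref{refined} now give the claim with $q=p(1-\gamma)/(1-p\gamma/2)$. This exponent lies in $(1,2]$ when $\gamma$ is small.

The integral in \eqref{tint} equals $\int_0^\infty\delta\,dt$. The times at which $\delta\le2Cw^2$ contribute a finite amount. At all other large times, $0<\delta\le2C\|\dot A\|^q$, and hence $\delta\le-C'\delta^{1-2/q}\dot\delta$. The right side is integrable, because $2-2/q>0$.
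\end{proof}

Put $\beta=\|\dot A\|_{L^\infty}+\|\nabla_A\dot A\|_{L^\infty}$ and $\ell(s,t)=\int_s^t\beta$. By \eqref{int} and \eqref{tint}, $\int_0^\infty(1+t)\beta^2dt<\infty$. The Cauchy-Schwarz and Hardy inequalities give, as $T\to\infty$,
\begin{equation}\label{ell}
\begin{gathered}
\ell(0,T)\le C\sqrt T,\qquad\ell(T,\Lambda T)\to0\ \text{ for each fixed }\Lambda>1,\\
\int_0^T\ell(s,T)^2ds\le4\int_0^Ts^2\beta(s)^2ds=o(T).
\end{gathered}
\end{equation}

\subsection{Linear instability.}
Write $L_t=L_{A(t)}$ and $\nu_a(t)=\langle L_ta,a\rangle/\|a\|^2$. Fix $C_0$ so large that the zeroth order term of $L_t$ is bounded by $C_0-1$. Then
$$\|\nabla_Aa\|^2+\|a\|^2\le(\nu_a+C_0)\|a\|^2,\qquad|\langle\dot L_ta,a\rangle|\le C\beta(\nu_a+C_0)^{1/2}\|a\|^2 .$$
Suppose that $\pm\partial_ta+L_ta=g$. Differentiating $\nu_a$ gives
$$
\pm\|a\|^2\dot\nu_a=\pm\langle\dot L_ta,a\rangle-2\|(L_t-\nu_a)a\|^2+2\langle(L_t-\nu_a)a,g\rangle .
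$$
Therefore, as long as $a\ne0$,
\begin{equation}\label{ray}
\pm\frac d{dt}\log\|a\|=-\nu_a+\frac{\langle g,a\rangle}{\|a\|^2},\qquad\pm\dot\nu_a\le C\beta(\nu_a+C_0)^{1/2}+\frac{\|g\|^2}{2\|a\|^2}.
\end{equation}

Let $U(t)b$ denote the solution of $\partial_tv+L_tv=0$ with $v(0)=b$.

\begin{lemma}\label{llin}
Suppose that $A_0$ does not relax. Then there are $c>0$, a Schwartz form $b\ne0$ and times $s_n\to\infty$ such that $v=U(\cdot)b$ satisfies $\nu_v(s_n)\le-c$ and $\|v(s_n)\|\ge\|b\|$.
\end{lemma}

\begin{proof}
Let $A_\infty$ be a limit along $T_n\to\infty$, as in \S\ref{scomp}. It is not an instanton. By Lemma \ref{lneg}, there are $c>0$ and forms $\psi_n$, supported in a fixed ball, such that $\|\psi_n\|=1$ and $\langle L_{T_n}\psi_n,\psi_n\rangle\le-4c$ for large $n$.

Solve the adjoint equation $-\partial_t\xi+L_t\xi=0$ on $[0,T_n]$ with $\xi(T_n)=\psi_n$. By \eqref{ray},
$$(\nu_\xi(s)+C_0)^{1/2}\le(C_0-4c)^{1/2}+C\ell(s,T_n).$$
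In particular $\xi$ never vanishes, and
$$
\nu_\xi(s)\le-4c+C\ell(s,T_n)+C\ell(s,T_n)^2 .
$$
By \eqref{ell} and \eqref{ray}, for large $n$,
$$
\|\xi(0)\|\ge e^{3cT_n},\qquad\|\nabla\xi(0)\|\le T_n\|\xi(0)\| .
$$
Kato's inequality gives $|\xi(0)|\le e^{C_0T_n}e^{T_n\Delta}|\psi_n|$. So $\|\xi(0)\|_{L^2(|x|\ge T_n^2)}\le1$ for large $n$.

Cut off $\xi(0)/\|\xi(0)\|$ outside the ball of radius $T_n^2$, and mollify at scale $T_n^{-2}$. This gives forms $b_n$ with $\langle b_n,\xi(0)\rangle\ge\frac12\|\xi(0)\|$. Each Schwartz seminorm of $b_n$ grows at most polynomially in $T_n$. By duality,
$$
\|U(T_n)b_n\|\ge\langle U(T_n)b_n,\psi_n\rangle=\langle b_n,\xi(0)\rangle\ge\tfrac12e^{3cT_n}.
$$
Since $e^{-cT_n}b_n\to0$ in the Schwartz space, the operators $e^{-cT_n}U(T_n)$ from that space to $L^2$ are not equicontinuous. By the Banach-Steinhaus theorem, there is a Schwartz form $b$ for which $e^{-ct}\|U(t)b\|$ is unbounded.

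Choose $s_n\to\infty$ such that the maximum of this function on $[0,s_n]$ is attained at $s_n$. Then $\|v(s_n)\|\ge\|b\|$. The derivative of the function at $s_n$ is nonnegative, so $\nu_v(s_n)\le-c$ by \eqref{ray}.
\end{proof}

\subsection{The nonlinear argument.}
In this subsection, Sobolev norms are defined by $\nabla_{A(t)}$. All covariant derivatives of $F_{A(t)}$ are bounded, uniformly in $t\ge0$. Let $a$ solve \eqref{dt} with $a(0)=\varepsilon b$. Standard energy estimates give a constant $C_1>0$ such that, as long as $\|a\|_{H^4}$ stays below a small constant,
\begin{equation}\label{energy}
\begin{gathered}
\|a(t)\|_{H^4}\le C\varepsilon e^{C_1t},\qquad\|a(t)-\varepsilon v(t)\|_{H^1}\le C\varepsilon^2e^{2C_1t},\\
\|N(a)\|\le C\|a\|_{H^4}\|a\|,\qquad\|a(t)\|_{H^4}\le C\sup_{[t-1,t]}\|a\|\quad(t\ge1).
\end{gathered}
\end{equation}
Take $\varepsilon=\varepsilon_n=e^{-3C_1s_n}$. Since $\nu_v(s_n)<0$, we have $\|v(s_n)\|_{H^1}\le C\|v(s_n)\|$. Lemma \ref{llin} and \eqref{energy} give, for large $n$,
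$$
\sup_{[0,s_n]}\|a\|_{H^4}=o(1),\qquad\|a(s_n)\|\ge\tfrac12\varepsilon_n\|b\|,\qquad\nu_a(s_n)\le-\tfrac34c .
$$

Fix a small $\theta>0$, independent of $n$. Let $[s_n,t_n]$ be the maximal interval on which $\|a\|\le\theta$ and $\nu_a\le-c/2$. On this interval $\|a\|_{H^4}\le C\theta$, by \eqref{energy} and continuity. So \eqref{ray} gives $\frac d{dt}\log\|a\|\ge c/4$. This has two consequences. First, $t_n\le\Lambda s_n$ with $\Lambda$ independent of $n$. Second,
$$
\int_{s_n}^{t_n}\frac{\|N(a)\|^2}{\|a\|^2}dt\le C\int_{s_n}^{t_n}\|a\|^2dt+o(1)\le\frac{C\theta^2}c+o(1).
$$
By \eqref{ray} and \eqref{ell},
$$\nu_a(t_n)\le-\tfrac34c+C\theta^2/c+o(1)<-\tfrac12c .$$
So the interval ends because $\|a(t_n)\|=\theta$.

Now expand the energy at time $t_n$, and use $\mathcal H_A(a)\le\langle L_Aa,a\rangle$:
\begin{align*}
YM(A+a)&\le YM(A)+\theta\|\dot A\|+\tfrac12\nu_a\theta^2+C\theta^3\\
&\le e(A_0)+o(1)-\tfrac14c\theta^2+C\theta^3 .
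\end{align*}
The left side is at least $e(A_0+\varepsilon_nb)$. For small $\theta$ and large $n$, Proposition \ref{p1} follows with $c_0=c\theta^2/8$.\qed

\section{Proof of Proposition \ref{p2}}\label{s5}

\subsection{The unperturbed solution.}
Convergence in the next lemma is known from \cite{DW2}. We also need the pointwise bounds.

\begin{lemma}\label{lconv}
Suppose that $A_0\in\Sch_\kappa\cap\Bd_K$ relaxes. Then $A(t)$ converges in every $C^j(\R^4)$ to an instanton $B$ of charge $\kappa$, and $B-A_*=O(|x|^{-3})$. Moreover, each of the following quantities tends to $0$ as $T\to\infty$:
\begin{equation}\label{small}
\begin{gathered}
\int_0^\infty\big\|e^{s\Delta}|F^+(T)|\big\|_{L^\infty}ds,\qquad\sup_x\jx^{15/4}|\dot A(T)|,\\
\sup_x\jx^{7/4}|A(T)-B|,\qquad\sup_x\jx^2|F(T)-F_B| .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof depend on $A_0$. By \eqref{moment} and \eqref{ext}, $|x|^2|F(x,t)|\to0$ as $|x|\to\infty$, uniformly in $t$.

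Lemma \ref{leps} gives $\|F^+(t)\|_{L^\infty}\le C\|F^+(t/2)\|/t=o(1/t)$. Inserting this in \eqref{dom} gives $\|F^+(t)\|_{L^\infty}\le Ct^{-3/2}$ for $t\ge1$. A second use of \eqref{dom} gives
$$
|F^+(t)|\le Ce^{t\Delta}|F^+(0)|\le C(t+\jx^2)^{-2}.
$$
So the first quantity in \eqref{small} is $O(1/T)$. By \eqref{int}, all covariant derivatives of $\dot A=-2D_A^*F^+$ belong to $L^1_tL^\infty_x$. Hence $A(t)$ converges smoothly to an instanton $B$. Its charge is $\kappa$, by \eqref{moment}.

For $t\ge1$, apply \eqref{int} with $r=\frac14\min(\jx,\sqrt t)$. This gives
$$
|\dot A|\le C(t+\jx^2)^{-2}\big(\jx^{-1}+t^{-1/2}\big).
$$
Integrating in time, we find $|B-A_0|\le C\jx^{-3}$. The same bound shows that the second and third quantities in \eqref{small} are $O(T^{-5/8})$. The fourth tends to $0$ by local convergence and the uniform decay of $|x|^2|F|$.
\end{proof}

Now let $A_0$ and $B$ be as in Proposition \ref{p2}. We have $B=O(|x|^{-3})$ both in our fixed trivialization and in the gauge of \eqref{tail}. So the transition function between the two has derivative $O(|x|^{-3})$, and it has a limit at infinity. After a constant conjugation of $\mu$, \eqref{tail} therefore holds in the fixed trivialization. This is the form $\mu$ of the proposition. Write $Z=Z_B$ and $b_R=b_{\mu,R}$. By the normalization of $\chi$,
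\begin{equation}\label{pair}
\lim_{R\to\infty}\langle b_R,Z\rangle=m(B)^2 .
\end{equation}

From here on, $C$ and the constants implicit in $O(\cdot)$ depend only on $\kappa,K,I_0$. Fix a universal $\eta\le\eta_0$ with $C_*C_\sharp\eta\le1/4$. By \eqref{unif}, there is $\rho=\rho(\kappa,K,I_0)\ge1$ such that
$$
\int_{|x|\ge\rho}|F_B|^2\le\frac{\eta^2}4,\qquad|x|^2|F_B|\le\frac\eta4\ \text{ for }|x|\ge\rho .
$$
Given a small $\varepsilon$, we first choose $T$ large and then $R$ large. Both depend on $A_0$ and $\varepsilon$. Let $A'(t)$ be the solution with datum $A_0+\varepsilon b_R$, and let $F'$ be its curvature. By assumption, $|F'|\le K$.

We measure $A'-B$ with the weight
$$
W(x)=\jx^{-7/4}+\min\big(R^{-3/4}\jx^{-1/4},\,R^{3/4}\jx^{-7/4}\big).
$$
Uniformly in $R$,
\begin{equation}\label{W}
|b_R|\le CW,\qquad\int_{\R^4}W\jx^{-3}dx\le C,\qquad\int_{\R^4}W^2\jx^{-2}dx\le C .
\end{equation}

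\subsection{The time interval $[0,T]$.}
In this subsection $T$ is fixed, $o(1)$ refers to $R\to\infty$, and $C_T$ may depend on $T$ and $A_0$.

The forms $b_R$ tend to $0$ in every $C^j(\R^4)$. By \eqref{dt} and the equation for the De Turck gauge transformation, $A'-A\to0$ in every $C^j(\R^4\times[0,T])$. In particular, on $[0,T]$ we have $C_*|F'|\le1/T$ outside a ball that does not depend on $R$.

Let $z'$ be one of $|F'|$, $|F'^+|$, $|\dot A'|$, and let $z$ be the corresponding quantity for $A$. Put $k=2$ in the first two cases and $k=3$ in the third. For large $R$,
$$z'(0)\le z(0)+C\varepsilon R^{-k}\mathbf 1_{R\le|x|\le2R}.$$
By \eqref{kato} and Duhamel's formula,
\begin{equation}\label{duh}
z'(t)\le3e^{t\Delta}z'(0)+C_Te^{-|x|}\le C\varepsilon R^{-k}\langle x/R\rangle^{-7}+C_T\jx^{-7}\qquad(t\le T).
\end{equation}
Since also $z'\to z$ uniformly, we obtain
\begin{equation}\label{zT}
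z'(T)\le z(T)+C\varepsilon R^{-k}\langle x/R\rangle^{-7}+o(1)\jx^{-6}.
\end{equation}
In the same way, \eqref{duh} with $k=3$ and uniform convergence give
\begin{equation}\label{AT}
|A'(T)-A(T)-\varepsilon b_R|\le\int_0^T|\dot A'-\dot A|\,dt\le o(1)\jx^{-7/4}.
\end{equation}

Combine \eqref{zT} and \eqref{AT} with Lemma \ref{lconv}. If $\varepsilon_0$ is small, $T$ is large, and then $R$ is large, we have
\begin{gather}
\sup_{[T-1,T]}\|F'^+\|_{L^\infty}+\|F'^+(T)\|+\int_0^\infty\big\|e^{s\Delta}|F'^+(T)|\big\|_{L^\infty}ds\le C\varepsilon,\label{H1}\\
|\dot A'(T)|\le C\varepsilon\jx^{-2}W,\qquad|A'(T)-B-\varepsilon b_R|\le\varepsilon^2\jx^{-7/4},\label{H2}\\
\int_{|x|\le\rho}|F'(T)|^2\ge8\pi^2\kappa-\frac{\eta^2}2,\qquad|x|^2|F'(T)|\le\eta\ \text{ for }|x|\ge\rho .\label{H3}
\end{gather}

\subsection{The time interval $[T,\infty)$.}
By \eqref{dom}, \eqref{H1} and a continuity argument, $|F'^+(t)|\le2e^{(t-T)\Delta}|F'^+(T)|$ when $\varepsilon_0$ is small. So $\|F'^+(t)\|\to0$, and the perturbed datum relaxes. Let $B'$ be its limit. Using also \eqref{int} with $r=1$, we get
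\begin{equation}\label{L1}
\int_T^\infty\big(\|F'^+\|_{L^\infty}+\|\dot A'\|_{L^\infty}+\|\nabla_{A'}\dot A'\|_{L^\infty}\big)dt\le C\varepsilon .
\end{equation}

Since $\partial_tF'=D_{A'}\dot A'$, the integral $\int_{|x|\le\rho}|F'|^2$ changes by at most $C\varepsilon$ after time $T$. Also $\|F'(t)\|^2\le8\pi^2\kappa+C\varepsilon^2$ for $t\ge T$, by \eqref{bog} and \eqref{H1}. With \eqref{H3}, this gives $\|F'(t)\|_{L^2(|x|\ge\rho)}\le\eta$ for all $t\ge T$. Now \eqref{ext} and \eqref{decay} yield
\begin{equation}\label{pot}
C_*|F'|\le\frac1{4|x|^2}\ \text{ for }|x|\ge2\rho,\ t\ge T,\qquad|F_{B'}|\le C\jx^{-4}.
\end{equation}

\begin{lemma}\label{ldisp}
For all $t\ge T$ we have $|A'(t)-B|\le C\varepsilon W$.
\end{lemma}

\begin{proof}
Let $y(x)=\int_T^t|\dot A'(x,s)|\,ds$. This function decreases rapidly in $x$, and $y\le C\varepsilon$ by \eqref{L1}. Integrate the last inequality of \eqref{kato} in time, and use \eqref{pot} and \eqref{H2}. In the sense of distributions,
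$$
-\Delta y-\frac y{4|x|^2}\le|\dot A'(T)|\le C\varepsilon|x|^{-2}W\qquad\text{for }|x|>2\rho .
$$
Let $\widetilde W$ be defined like $W$, with $|x|$ in place of $\jx$. For $\alpha\in\{1/4,7/4\}$ we have $-\Delta|x|^{-\alpha}=\frac7{16}|x|^{-\alpha-2}$. A minimum of supersolutions is a supersolution, so
$$
-\Delta\widetilde W-\frac{\widetilde W}{4|x|^2}\ge\frac3{16}\frac{\widetilde W}{|x|^2}.
$$
If $C'=C'(\kappa,K,I_0)$ is large, then $(y-C'\varepsilon\widetilde W)_+$ is a subsolution of the homogeneous equation in $|x|>2\rho$. It has bounded support and vanishes on $|x|=2\rho$. By Hardy's inequality $\int|\nabla u|^2\ge\int u^2/|x|^2$, it vanishes identically. Thus $y\le C\varepsilon W$ on $\R^4$. The lemma follows from \eqref{H2} and \eqref{W}.
\end{proof}

\subsection{An almost conserved pairing.}
For $t\ge T$ define
$$
P(t)=\int_{\R^4}\langle A'(t)-B,Z\rangle\,dx .
$$
The integral converges, by Lemma \ref{ldisp}, \eqref{W} and the bound $|Z|\le C\jx^{-3}$. Since $\dot A'=-2D_{A'}^*F'^+$ and $(D_BZ)^+=0$,
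$$
\dot P=-2\int\langle F'^+,D_{A'}Z\rangle=-2\int\big\langle F'^+,[(A'-B)\wedge Z]\big\rangle .
$$
Hence $|\dot P|\le C\varepsilon\|F'^+\|_{L^\infty}$. By \eqref{L1}, $P$ changes by $O(\varepsilon^2)$ in total. By \eqref{H2} and \eqref{pair}, $P(T)=\varepsilon m(B)^2+O(\varepsilon^2)$ for large $R$. Put $h=B'-B$ and let $t\to\infty$. Dominated convergence gives
\begin{equation}\label{hZ}
|h|\le C\varepsilon W,\qquad\langle h,Z\rangle=\varepsilon\,m(B)^2+O(\varepsilon^2).
\end{equation}

\subsection{The change of the second moment.}
Let $G=F_{B'}-F_B=D_Bh+h\wedge h$. Then
$$
I(B')-I(B)=2\int|x|^2\langle G,F_B\rangle+\int|x|^2|G|^2 .
$$
In the first term we integrate by parts and use \eqref{Z}. There is no boundary term at infinity, because $h$ decays like $|x|^{-7/4}$. By \eqref{W} and \eqref{hZ},
$$
2\int|x|^2\langle G,F_B\rangle=-4\langle h,Z\rangle+O\Big(\int|h|^2\jx^{-2}\Big)=-4\varepsilon\,m(B)^2+O(\varepsilon^2).
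$$

For the second term, put $r=1/\varepsilon$. Let $\zeta$ be a cut-off function that equals $1$ on $B_r$ and is supported in $B_{2r}$, with $|\nabla\zeta|\le2/r$. By \eqref{unif} and \eqref{pot}, $|G|\le C\jx^{-4}$. So the region $|x|\ge r$ contributes at most $Cr^{-2}=C\varepsilon^2$.

Both $B$ and $B'$ are Yang-Mills, so $D_B^*G=h\#F_{B'}$. Therefore
\begin{align*}
\int\zeta^2|x|^2|G|^2&=\int\langle h,D_B^*(\zeta^2|x|^2G)\rangle+\int\zeta^2|x|^2\langle h\wedge h,G\rangle\\
&\le C\int\zeta|x||G||h|+C\int|h|^2\jx^{-2}.
\end{align*}
By the Cauchy-Schwarz inequality, for large $R$,
$$
\int\zeta^2|x|^2|G|^2\le C\int_{B_{2r}}|h|^2+C\varepsilon^2\le C\varepsilon^2\big(r^{1/2}+R^{-3/2}r^{7/2}\big)\le C\varepsilon^{3/2}.
$$
Adding these estimates proves Proposition \ref{p2}.\qed

\section{Generic bubbling on closed manifolds}\label{sclosed}

We prove Theorem \ref{t3}. The flow on $M$ is global by \cite{W2}, and $e$ is upper semicontinuous on the Fr\'echet space of smooth connections on $E$. Its continuity points form a residual set. Let $A_0$ be one of them, and suppose that \eqref{full} fails.

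\subsection{The limit is weakly stable.}
The curvature is bounded along a sequence $t_n\to\infty$. By the maximum principle, it is bounded on intervals $[t_n,t_n+\tau]$ of a fixed length. So a subsequence of $A(t_n+\tau)$ converges smoothly, modulo gauge, to a Yang-Mills connection $A_\infty$. It is a standard consequence of the {\L}ojasiewicz-Simon inequality that a solution with such a limit point converges smoothly, to a connection gauge equivalent to $A_\infty$; see \cite{Simon,Yang,Feehan}. In particular its curvature is bounded.

Suppose that $A_\infty$ is not weakly stable. Projecting a negative direction of $\mathcal H_{A_\infty}$ onto $\ker D_{A_\infty}^*$ gives a smooth $\psi$ with $\langle L_{A_\infty}\psi,\psi\rangle<0$. This takes the place of Lemma \ref{lneg}. Section \ref{s4} then applies with the following changes:
\begin{itemize}
\item both $\R^4$ and $S^4$ are replaced by $M$, and the weight $\jx$ by $1$;
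\item Schwartz forms are replaced by smooth forms, and no cut-off is needed in Lemma \ref{llin};
\item the evolution equations and $L_A$ acquire bounded zeroth order terms from the curvature of $M$.
\end{itemize}
We conclude that $e$ is discontinuous at $A_0$, a contradiction. This proves the first assertion.

\subsection{The three examples.}
It suffices to show that a bundle with $c_2(E)=1$ over these manifolds carries no weakly stable Yang-Mills connection. This property is conformally invariant, so we use the homogeneous metrics. Bourguignon and Lawson \cite{BL} proved that a weakly stable $SU(2)$ Yang-Mills connection on a compact oriented homogeneous four-manifold is self-dual, anti-self-dual or abelian. A self-dual connection has $c_2\le0$, so two cases remain.

\emph{Abelian connections.} The curvature of a non-flat abelian Yang-Mills connection is a harmonic form with values in a flat real line subbundle of the adjoint bundle. This line bundle is trivial. Indeed, two of the manifolds are simply connected, and on a flat torus harmonic forms are parallel. So $E=L\oplus L^{-1}$ and $c_2(E)=-c_1(L)^2$. This number is nonpositive on $\mathbb{CP}^2$, and it is even on $S^2\times S^2$ and on $T^4$.

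\emph{Anti-self-dual connections.} On a flat torus there are none with $c_2=1$, by a theorem of Braam and van Baal \cite{BvB}. The other two manifolds are K\"ahler, with positive scalar curvature and $\chi(\mathcal O)=1$. An anti-self-dual connection makes $E$ holomorphic, and the Riemann-Roch formula gives $\chi(E)=2-c_2(E)=1$. The Bochner formula gives $H^2(E)\cong H^0(E^*\otimes K_M)^*=0$. Hence $E$ has a nonzero holomorphic section. By the Bochner formula again, this section is parallel, so $c_2(E)=0$. This contradiction completes the proof of Theorem \ref{t3}.\qed

\section*{Appendix: Two computations}

\begin{proof}[Proof of Lemma \ref{leps}]
Rescale so that $r=1$. In the first case, work on $B_1(x)\times[t-1,t]$ with $d(y,s)=\min(1-|y-x|,\sqrt{s-t+1})$. In the second case, work on $B_1(x)\times[T,t]$ with $d(y,s)=1-|y-x|$.

Let $d^2u$ attain a positive maximum at $(y_0,s_0)$, and let $d_0,u_0$ be the values of $d,u$ there. Put $\varrho=\min(d_0/2,u_0^{-1/2})$. Then $u\le4u_0$ on the backward cylinder of radius $\varrho$ at $(y_0,s_0)$. On this cylinder,
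$$
\big(e^{-4C_*u_0(s-s_0+\varrho^2)}u-\eta\big)_+
$$
is a subsolution of the heat equation. In the second case the cylinder may reach below time $T$. The function then vanishes at time $T$, and we extend it by zero. The mean value inequality gives
$$u_0\le C\eta(1+\varrho^{-2})\le C\eta(d_0^{-2}+u_0).$$
If $\eta_0$ is small, then $u(x,t)\le d_0^2u_0\le C\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ladhm}]
Identify $\R^4$ with the quaternions $\HH$ in such a way that $dx\wedge d\bar x$ is anti-self-dual. By the ADHM theorem \cite{ADHM,Atiyah}, every instanton of charge $\kappa$ arises as follows. There are a row $\lambda=(\lambda_1,\dots,\lambda_\kappa)\in\HH^\kappa$ and a symmetric quaternionic $\kappa\times\kappa$ matrix $Y$ such that, with
$$
\mathsf D(x)=\begin{pmatrix}\lambda\\Y-x\end{pmatrix},
$$
the matrix $\mathsf D^*\mathsf D$ is real and invertible for all $x$. If $(n_0,n)\in\HH\oplus\HH^\kappa$ is a unit vector spanning $\ker\mathsf D(x)^*$, then
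$$
F_B=n^*\,dx\,(\mathsf D^*\mathsf D)^{-1}\wedge d\bar x\;n .
$$
For large $|x|$ choose $n_0>0$. Then $n_j=|x|^{-2}x\bar\lambda_j+O(|x|^{-2})$ and $\mathsf D^*\mathsf D=|x|^2+O(|x|)$. Hence
$$
F_B=|x|^{-6}\sum_{j=1}^\kappa\lambda_j\,\bar x\,(dx\wedge d\bar x)\,x\,\bar\lambda_j+O(|x|^{-5}).
$$
The components of $\bar x(dx\wedge d\bar x)x$ span $\operatorname{Im}\HH$. So $m(B)=0$ means that
$$
\sum_{j=1}^\kappa\lambda_j\tau\bar\lambda_j=0\qquad\text{for all }\tau\in\operatorname{Im}\HH .
$$

Suppose that this holds with $\kappa\le3$. There is a unit quaternion $p$ that is orthogonal in $\R^4$ to all the $\lambda_j$. The quaternions $p_j=\bar p\lambda_j$ are imaginary, and they satisfy the same equation. For imaginary $p_j\ne0$, the map $\tau\mapsto p_j\tau\bar p_j$ of $\operatorname{Im}\HH$ is $|p_j|^2$ times a rotation through $\pi$. Its trace is therefore $-|p_j|^2$. Taking traces, we find that all $\lambda_j$ vanish. Then $n=0$ for large $|x|$, so $B$ is flat by analyticity. This contradicts $\kappa\ge1$.
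\end{proof}

For $\kappa=4$, the last displayed equation has the solution $\lambda=(1,i,j,k)$. This is the only point at which the proof of Theorem \ref{t1} breaks down in higher charge.

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967).

\bibitem{Atiyah} M. F. Atiyah, \emph{Geometry of Yang-Mills fields}, Scuola Normale Superiore, Pisa, 1979.

\bibitem{ADHM} M. F. Atiyah, V. G. Drinfeld, N. J. Hitchin and Yu. I. Manin, Construction of instantons, \emph{Phys. Lett. A} 65 (1978).

\bibitem{BL} J.-P. Bourguignon and H. B. Lawson, Stability and isolation phenomena for Yang-Mills fields, \emph{Comm. Math. Phys.} 79 (1981).

\bibitem{BvB} P. J. Braam and P. van Baal, Nahm's transformation for instantons, \emph{Comm. Math. Phys.} 122 (1989).

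\bibitem{DW1} A. Dayaprema and A. Waldron, Parabolic gap theorems for the Yang-Mills energy, preprint, 2024.

\bibitem{DW2} A. Dayaprema and A. Waldron, Convergence of the Yang-Mills flow on ALE gravitational instantons, arXiv:2605.10814.

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{Feehan} P. M. N. Feehan, Global existence and convergence of solutions to gradient systems and applications to Yang-Mills gradient flow, arXiv:1409.1525.

\bibitem{FM} P. M. N. Feehan and M. Maridakis, {\L}ojasiewicz-Simon gradient inequalities for coupled Yang-Mills energy functions, \emph{Mem. Amer. Math. Soc.} (2020), arXiv:1510.03815.

\bibitem{GG} P. G\'erard and S. Grellier, The cubic Szeg\H{o} equation and Hankel operators, \emph{Ast\'erisque} 389 (2017).

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau-Lifshitz, and Schr\"odinger maps on $\R^2$, \emph{Comm. Math. Phys.} 300 (2010).

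\bibitem{Hani} Z. Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 211 (2014).

\bibitem{Naito} H. Naito, Finite time blowing-up for the Yang-Mills gradient flow in higher dimensions, \emph{Hokkaido Math. J.} 23 (1994).

\bibitem{OT} S.-J. Oh and D. Tataru, The Yang-Mills heat flow and the caloric gauge, arXiv:1709.08599.

\bibitem{Rade} J. R{\aa}de, On the Yang-Mills heat equation in two and three dimensions, \emph{J. Reine Angew. Math.} 431 (1992).

\bibitem{SS} L. Sadun and J. Segert, Non-self-dual Yang-Mills connections with quadrupole symmetry, \emph{Comm. Math. Phys.} 145 (1992).

\bibitem{Schlatter} A. Schlatter, Long-time behaviour of the Yang-Mills flow in four dimensions, \emph{Ann. Global Anal. Geom.} 15 (1997).

\bibitem{SST} A. Schlatter, M. Struwe and A. S. Tahvildar-Zadeh, Global existence of the equivariant Yang-Mills heat flow in four space dimensions, \emph{Amer. J. Math.} 120 (1998).

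\bibitem{SSU} L. M. Sibner, R. J. Sibner and K. Uhlenbeck, Solutions to Yang-Mills equations that are not self-dual, \emph{Proc. Nat. Acad. Sci. U.S.A.} 86 (1989).

\bibitem{Simon} L. Simon, Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).

\bibitem{SWZ} Y. Sire, J. Wei and Y. Zheng, Infinite time bubbling for the $SU(2)$ Yang-Mills heat flow on $\R^4$, arXiv:2208.13875.

\bibitem{SWZZ} Y. Sire, J. Wei, Y. Zheng and Y. Zhou, Global oscillatory solutions for the Yang-Mills heat flow, arXiv:2601.21017.

\bibitem{Struwe} M. Struwe, The Yang-Mills flow in four dimensions, \emph{Calc. Var. Partial Differential Equations} 2 (1994).

\bibitem{Uh1} K. Uhlenbeck, Removable singularities in Yang-Mills fields, \emph{Comm. Math. Phys.} 83 (1982).

\bibitem{Uh2} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, \emph{Comm. Math. Phys.} 83 (1982).

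\bibitem{W1} A. Waldron, Instantons and singularities in the Yang-Mills flow, \emph{Calc. Var. Partial Differential Equations} 55 (2016).

\bibitem{W2} A. Waldron, Long-time existence for Yang-Mills flow, \emph{Invent. Math.} 217 (2019).

\bibitem{Yang} B. Yang, The uniqueness of tangent cones for Yang-Mills connections with isolated singularities, \emph{Adv. Math.} 180 (2003).

\end{thebibliography}
\end{document}
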